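# Smoluchowski–Kramers approximation for the damped stochastic wave equation with multiplicative white noise in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the damped stochastic wave equation with linear multiplicative noise of critical strength, when the mass $\mu$ and the correlation length $\varepsilon$ of the noise both vanish. In dimension two, the Smoluchowski–Kramers approximation holds in law if and only if $\mu\log(1/\varepsilon)\to0$. The limit is then the critical stochastic heat flow. When $\mu$ is of order $1/\log(1/\varepsilon)$ in dimension two, or of order $\varepsilon$ in dimension three, the limit is a different non-Gaussian field. It solves a heat equation whose noise variance solves a second heat equation, forced by the renormalized square of the solution. We prove that this singular system is globally well-posed.

## 1 Introduction

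Consider a damped elastic medium of mass density $\mu$ in a rapidly fluctuating potential,
$$\mu\,\partial_t^2u^\varepsilon+\partial_tu^\varepsilon=\Delta u^\varepsilon+\beta u^\varepsilon\xi_\varepsilon,\qquad u^\varepsilon(0)=u_0,\quad\partial_tu^\varepsilon(0)=v_0,\qquad x\in\mathbb R^d.\tag{1.1}$$
Here $\xi_\varepsilon$ is a space-time white noise $\xi$ mollified in space at scale $\varepsilon$. The Smoluchowski–Kramers approximation replaces (1.1), for small $\mu$, by the Itô equation
$$\partial_tu=\Delta u+\beta u\,\xi_\varepsilon,\qquad u(0)=u_0.\tag{1.2}$$

Cerrai and Freidlin justified this approximation for additive noise [6] and for multiplicative white noise in dimension one [7]. Salins [17] treated multiplicative noise in every dimension, under the conditions on the covariance that make the heat equation function valued. Later work covers state-dependent friction [8], rates of convergence [3] and irregular drifts [4]. For white noise in dimension two, the results [13, 19] concern additive noise. This paper addresses multiplicative white noise in dimensions two and three, where the solutions have no function-valued random limit.

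For (1.2) the white noise limit requires $\beta\to0$. When $d=2$ there is a critical window around $\beta^2=4\pi/\log(1/\varepsilon)$, found by Bertini and Cancrini [2]. In this window the solutions converge to the critical stochastic heat flow. That object was constructed by Caravenna, Sun and Zygouras [5], and the convergence of (1.2) is due to Tsai [18]; see also [11]. When $d=3$ the second moment is critical at $\beta^2\sim c\varepsilon$. Below this value the limit is deterministic, with Gaussian corrections [9].

We take $\beta$ in the critical window. The behavior of (1.1) is decided by a number $m$. Up to a constant, $m$ is the limit of $\mu\log(1/\varepsilon)$ if $d=2$ and of $\mu/\varepsilon$ if $d=3$. For $0<m<\infty$ we prove that $u^\varepsilon$ converges in law to the unique solution of
$$\begin{cases}\partial_tu=\Delta u+\sqrt E\,\xi,&u(0)=u_0,\\ m\big(\partial_t-\tfrac1d\Delta\big)E=u^2-\infty\cdot E+\theta E,&E(0)=0,\end{cases}\tag{1.3}$$
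where $\theta$ is the position in the window. To our knowledge this equation is new. In dimension three it gives a non-Gaussian white noise limit of a linear equation with multiplicative noise. In dimension two we also prove that the Smoluchowski–Kramers approximation holds exactly when $m=0$. The case $d=3$, $m=0$ and nonlinear noise coefficients are not treated.

The field $E$ has a simple origin. Modes with frequency above $\mu^{-1/2}$ are underdamped, and all lose their energy in a time of order $\mu$. The noise uses this energy to create new waves. At criticality the cycle repeats about $\beta^{-2}$ times, so energy is stored for a time of order $\mu\beta^{-2}\asymp m$. When $m>0$ the stored energy survives as a second unknown. Its effect on second moments resembles the effective-range correction at a narrow Feshbach resonance [16].

The proofs rest on three observations. First, after a Laplace transform the two-point function of (1.1) is governed by a self-adjoint Schrödinger operator, which can be expanded at threshold as in [1, 2]. Second, $(u^\varepsilon)^2$ is a double stochastic integral with a small kernel, and this gives all moments without any many-body analysis. Third, $\sqrt E$ is very close to a Hilbert norm of $u$, which restores a Lipschitz property and gives uniqueness. For $m=0$ we also use a Lindeberg exchange over time intervals, an idea taken from [18].

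Sections 2 and 3 contain the assumptions and the meaning of (1.3). The main results are in Section 4. Section 5 studies the wave kernel and Section 6 proves moment bounds. Well-posedness of (1.3) is proved in Section 7 and convergence in Section 8.

## 2 Assumptions and notations

**Assumption 2.1.** The dimension is $d\in\{2,3\}$ and $u_0,v_0\in C_c^\infty(\mathbb R^d)$. The noise is $\xi_\varepsilon=\rho_\varepsilon*\xi$, where $\rho_\varepsilon=\varepsilon^{-d}\rho(\cdot/\varepsilon)$ and $\rho\in C_c^\infty$ is radial, nonnegative and of integral one.

Set $R=\rho*\rho$ and $R_\varepsilon=\rho_\varepsilon*\rho_\varepsilon$. Let $P_t$ be the kernel of $e^{t\Delta}$. Define $G_t$ by
$$\mu\hat G''+\hat G'+|k|^2\hat G=0,\qquad\hat G_0=0,\quad\hat G_0'=1/\mu .$$
We allow $\mu=0$, in which case $G=P$. All kernels and fields vanish at negative times. Let $\bar u^\varepsilon$ solve (1.1) with $\beta=0$. The mild solution of (1.1) solves
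$$u^\varepsilon(t)=\bar u^\varepsilon(t)+\beta\int_0^tG_{t-s}*\big(u^\varepsilon(s)\,\xi_\varepsilon(ds)\big).\tag{2.1}$$
The $G_t$ are sub-probability measures (Lemma 5.1) and $R_\varepsilon$ is bounded. For fixed $\varepsilon$, Picard iteration therefore gives a unique $L^2(\Omega)$-continuous solution [10]. All moments of $u^\varepsilon(t,x)$ and of $|u^\varepsilon(t)|_{L^2}$ are bounded on bounded time intervals.

Let $\Gamma_\Lambda=\int_0^\infty e^{-\Lambda t}P_{2t}\,dt$ be the kernel of $(\Lambda-2\Delta)^{-1}$. The function $\Gamma_1-\Gamma_\Lambda$ is continuous, and its value at the origin is
$$\psi(\Lambda)=\int_0^\infty\frac{e^{-t}-e^{-\Lambda t}}{(8\pi t)^{d/2}}\,dt=\begin{cases}(\log\Lambda)/(8\pi),&d=2,\\(\sqrt\Lambda-1)/(8\sqrt2\,\pi),&d=3.\end{cases}$$

Let $b_\varepsilon$ be the norm of $\sqrt{R_\varepsilon}(1-2\Delta)^{-1}\sqrt{R_\varepsilon}$ on $L^2(\mathbb R^d)$. When taking limits of such operators we conjugate by the unitary dilation by $\varepsilon$. The kernel then becomes $\sqrt{R(x)}\,\Gamma_1(\varepsilon(x-y))\sqrt{R(y)}$. Expanding $\Gamma_1$ at the origin gives
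$$b_\varepsilon=\tfrac1{4\pi}\log(1/\varepsilon)+c_R+o(1)\quad(d=2),\qquad b_\varepsilon\sim c_R'/\varepsilon\quad(d=3).$$
After division by $b_\varepsilon$ the operator converges in norm. The limit is $\sqrt R\otimes\sqrt R$ if $d=2$, and a multiple of $\sqrt R(-\Delta)^{-1}\sqrt R$ if $d=3$. It is compact, and its top eigenvalue is simple by Perron–Frobenius. So the top eigenvalue $b_\varepsilon$ has a spectral gap at least $cb_\varepsilon$, and its radial unit eigenfunction $\phi_\varepsilon\ge0$ converges to some $\phi$. Put $\sigma=\langle\phi,\sqrt R\rangle^2>0$.

**Assumption 2.2.** As $\varepsilon\to0$, the parameters $\mu=\mu_\varepsilon\geq0$ and $\beta=\beta_\varepsilon$ satisfy
$$\mu\to0,\qquad\beta^{-2}=b_\varepsilon-\sigma\theta+o(1),\qquad\mu b_\varepsilon/\sigma\to m$$
for some $\theta\in\mathbb R$ and $m\in[0,\infty]$.

Fix $\lambda_0\ge1$ with $\psi(\lambda_0)\ge2|\theta|+1$. We write $z=(t,x)$, $w=(s,y)$ and $|z|=|t|^{1/2}+|x|$. The *transform* of a kernel is its integral against $e^{-\lambda t-i\zeta\cdot x}$. The norm of $L^p(\Omega)$ is $\|\cdot\|_p$, and BDG means the Burkholder–Davis–Gundy inequality. Constants $c,C$ never depend on $\varepsilon$. Estimates hold for $\varepsilon$ below a threshold that may depend on fixed parameters such as $p,\lambda,T$.

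## 3 The limit equation

We define renormalized squares in a way that applies to both (1.1) and (1.3). For (1.1) take $a=\beta u^\varepsilon$ and $\bar u=\bar u^\varepsilon$. For (1.3) take $a=\sqrt E$, $\bar u(t)=P_t*u_0$ and $G=P$, and replace $\xi_\varepsilon$ by $\xi$.

Set $M(f)=\int fa\,d\xi_\varepsilon$. Its quadratic variation is at most $\int f^2a^2$. For a symmetric kernel $F$ set
$$I(F)=2\iint_{s'<s}F(w,w')M(dw')M(dw).$$
Then $I(f\otimes f)=M(f)^2-\langle M(f)\rangle$. Let $|f|_\lambda^2=\int e^{\lambda s}f^2$ and $|F|_\lambda^2=\iint e^{\lambda(s+s')}F^2$, integrating over positive times. If $p\ge2$ and $\|a(w)\|_{2p}^2\le Xe^{\lambda s}$, the BDG, Minkowski and Hölder inequalities give
$$\|M(f)\|_{2p}\le C_pX^{1/2}|f|_\lambda,\qquad\|I(F)\|_p\le C_pX|F|_\lambda.\tag{3.1}$$

Let $g_{t,x}(s,y)=G_{t-s}(x-y)$. For a finite signed measure $\Phi(dt,dx,dy)$ on $\{t\ge0\}$, symmetric in $x,y$, put
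$$f_\Phi=\int\bar u(t,y)g_{t,x}\,d\Phi,\qquad F_\Phi=\int g_{t,x}\otimes g_{t,y}\,d\Phi .$$
When these are square integrable, define
$$\mathcal W(\Phi)=\int\bar u(t,x)\bar u(t,y)\,d\Phi+2M(f_\Phi)+I(F_\Phi).\tag{3.2}$$
This is the integral against $\Phi$ of $u(t,x)u(t,y)$ minus its Itô correction. A function $\Phi(t,x)$ is identified with a measure on $\{x=y,\ t\geq0\}$.

For $m<\infty$ and $\Lambda\ge0$ define
$$\ell_\Lambda(\lambda,\zeta)=m\big(\lambda+|\zeta|^2/d\big)+\psi\big(\Lambda+\lambda+|\zeta|^2/2\big)-\theta,\qquad\kappa_\Lambda=\psi(\Lambda+\lambda_0).$$

**Lemma 3.1.** There is a nonnegative measure $\mathcal R_\Lambda$ on $\{t\ge0\}$ whose transform is $1/\ell_\Lambda$ for $\lambda\geq\lambda_0$. If $m>0$ it is a function. In that case, for every $K$, uniformly in $\Lambda$ and $t\le T$,
$$|\partial_t^j\nabla^n\mathcal R_\Lambda(z)|\le C|z|^{-d-2j-n}\big(1+\sqrt{\kappa_\Lambda}\,|z|\big)^{-K}.\tag{3.3}$$

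*Proof.* Since $\psi'$ is completely monotone, so is $e^{-\tau\psi}$. Hence $e^{-\tau\ell_\Lambda}$ is the transform of a positive mixture of heat kernels. Integrating over $\tau>0$ gives $\mathcal R_\Lambda$.

Now let $m>0$, $\lambda=\lambda_0+i\omega$ and $N^2=\kappa_\Lambda+|\omega|+|\zeta|^2$. The real part of the $\psi$ term is at least $\kappa_\Lambda$, and its imaginary part has the sign of $\omega$. Thus $|\ell_\Lambda|\ge cN^2$. Differentiation gives $|\partial_\omega^j\nabla_\zeta^n\ell_\Lambda^{-1}|\le CN^{-2-2j-n}$. A dyadic decomposition in $N$ and integration by parts give (3.3). ∎

We write $\ell=\ell_0$, $\mathcal R=\mathcal R_0$ and $\bar E=\mathcal R*(P_\cdot*u_0)^2$.

**Definition 3.2.** Let $0<m<\infty$. A solution of (1.3) consists of a predictable field $E\ge0$ and the distribution $u(t)=P_t*u_0+\int_0^tP_{t-s}*M(ds)$. We require that $\sup_{t\le T,x}\|E(t,x)\|_p<\infty$ for all $p,T$, and that for every $z$, almost surely,
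$$E(z)=\mathcal W\big(\mathcal R(z-\cdot)\big).\tag{3.4}$$

By (3.3) and Lemma 6.1 below, the right side is well defined and $L^2(\Omega)$-continuous in $z$. Its mean is $\bar E(z)$.

*Remark 3.3.* By Itô's formula, $(P_\tau*u(t))^2-\int_0^tP_{\tau+s}^2*E(t-s)\,ds$ converges to $\mathcal W$ as a distribution when $\tau\to0$. Let $C_\tau=\int_\tau^\infty e^{-t}(8\pi t)^{-d/2}dt$. Since $P_t^2=(8\pi t)^{-d/2}P_{t/2}$, the difference between $C_\tau$ and the transform of $P^2_{\tau+s}1_{s>0}$ tends to $\psi(\lambda+|\zeta|^2/2)$. So (3.4) is the mild form of
$$m\big(\partial_t-\tfrac1d\Delta\big)E=\lim_{\tau\to0}\big[(P_\tau*u)^2-C_\tau E\big]+\theta E .$$

## 4 Main results

Assumptions 2.1 and 2.2 are in force from now on. The first result is that the limit equation is well-posed.

**Theorem 4.1.** Let $d\in\{2,3\}$ and $0<m<\infty$. On any filtered probability space carrying a white noise, (1.3) has a global solution. It is pathwise unique and unique in law. If $u_0\ne0$, then $u$ is not Gaussian.

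The second result identifies (1.3) as a small-mass limit. Define $E^\varepsilon=\beta^2u^\varepsilon\,(R_\varepsilon*u^\varepsilon)$.

**Theorem 4.2 (Limit at critical mass).** Let $d\in\{2,3\}$ and $0<m<\infty$. For every $T$, $u^\varepsilon$ converges in law in $C([0,T]:\mathcal S')$ to the solution $u$ of (1.3). Tested against finitely many test functions, $(u^\varepsilon,E^\varepsilon)$ converges jointly in law to $(u,E)$, with all moments.

If $m=\infty$, then $\langle u^\varepsilon(t),\varphi\rangle\to\langle P_t*u_0,\varphi\rangle$ in $L^2(\Omega)$ for all $t\geq0$ and $\varphi\in\mathcal S$.

For the third result we recall [18], after the time change $t\mapsto2t$. Let $d=2$. For each $\theta$ there is an explicit $\beta_\varepsilon$ as in Assumption 2.2 for which the fundamental solution of (1.2) converges in law to the critical stochastic heat flow. The convergence is as a continuous process of measures on $\mathbb R^2\times\mathbb R^2$ with the vague topology.

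**Theorem 4.3 (Smoluchowski–Kramers approximation).** Let $d=2$.

1. If $m=0$, then $u^\varepsilon$ converges in law in $C([0,T]:\mathcal S')$ to the same limit as (1.2), namely the critical stochastic heat flow applied to $u_0$.
2. If $u_0\ne0$, the limits for $(m,\theta)\in[0,\infty)\times\mathbb R$ are random and have pairwise different laws.

Consequently, for $u_0\ne0$, equations (1.1) and (1.2) have the same limit in law if and only if $\mu\log(1/\varepsilon)\to0$.

## 5 Estimates on the wave kernel

Put $\gamma=1+\mu\lambda$ and $\omega(k)=\min(|k|^2,1/\mu)$. Let $c_\lambda$ be the kernel of $(\lambda/2-\Delta)^{-1}$.

**Lemma 5.1.** Each $G_t$ is a nonnegative measure of mass at most one, and
$$|\hat G_t(k)|\le C|k|^{-1}\omega(k)^{1/2}e^{-\omega(k)t/4},\qquad|\hat{\bar u}^\varepsilon(t,k)|\le|\hat u_0(k)|+\mu|\hat v_0(k)|.\tag{5.1}$$
As $\mu\to0$, $\hat G_t(k)\to e^{-|k|^2t}$ for $t>0$, and $\hat{\bar u}^\varepsilon(t,k)\to e^{-|k|^2t}\hat u_0(k)$ locally uniformly in $t$. For $\lambda>0$ and $t\geq0$,
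$$\int_0^\infty e^{-\lambda s}\hat G_s\big(k+\tfrac\zeta2\big)\hat G_s\big(k-\tfrac\zeta2\big)ds=\frac1{\gamma\big(2|k|^2+\frac{|\zeta|^2}2+\lambda+\frac{\mu\lambda^2}2\big)+\frac{2\mu}\gamma(k\cdot\zeta)^2},\tag{5.2}$$
$$\int_0^\infty e^{-\lambda(s+t/2)}G_s*G_{s+t}\,ds=\frac1{2\gamma}\int_t^\infty e^{-\lambda s/2}G_s\,ds\le c_\lambda,\tag{5.3}$$
$$\int_{\mathbb R}|\hat G_{s+t}(k)-\hat G_s(k)|^2ds\le t.\tag{5.4}$$

*Proof.* We may assume $\mu>0$. The kernel $e^{t/2\mu}G_t$ solves $\mu\partial_t^2f-\Delta f=f/(4\mu)$. The undamped wave kernel is nonnegative for $d\le3$, so Duhamel iteration gives $G_t\geq0$. Its mass is $1-e^{-t/\mu}$. The bounds (5.1) and the two limits are Lemma 5.1 of [17] and the convergence theorem in Section 5 of [17], with $|k|^2$ as the eigenvalue.

We have
$$\hat G_t(k)=e^{-t/2\mu}\,\frac{\sin(t\varpi/\mu)}\varpi,\qquad\varpi^2=\mu|k|^2-\tfrac14 .\tag{5.5}$$
So (5.2) follows from
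$$\int_0^\infty e^{-\gamma t}\frac{\sin\varpi_1t}{\varpi_1}\frac{\sin\varpi_2t}{\varpi_2}dt=\frac{2\gamma}{\gamma^4+2\gamma^2(\varpi_1^2+\varpi_2^2)+(\varpi_1^2-\varpi_2^2)^2}.$$

Let $q=|k|^2+\lambda/2+\mu\lambda^2/4$. The Fourier transforms of both integrals in (5.3) solve $\mu f''+\gamma f'+qf=0$ with $f(0)=1/(2\gamma q)$ and $f'(0)=0$. They therefore agree. The second integral decreases in $t$ and is at most $c_\lambda$ at $t=0$. The same identity with $\lambda=0$ and $k\neq0$ shows that the integral in (5.4) equals $\int_0^t\hat G_s(k)ds$. ∎

Let $\Gamma_{\lambda,\zeta}$ be the inverse Fourier transform in $k$ of (5.2). Define the nonnegative self-adjoint operator
$$B_{\lambda,\zeta}f=\sqrt{R_\varepsilon}\;\Gamma_{\lambda,\zeta}*(\sqrt{R_\varepsilon}f).$$
Note that $B_{\lambda,\zeta}\le B_{\lambda,0}$.

**Lemma 5.2.**

1. Let $m<\infty$ and $\lambda\ge\lambda_0$. Locally uniformly in $\zeta$,
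$$\beta^{-2}-\|B_{\lambda,\zeta}\|\to\sigma\ell(\lambda,\zeta),\qquad(\beta^{-2}-B_{\lambda,\zeta})^{-1}\to\frac{\phi\otimes\phi}{\sigma\ell(\lambda,\zeta)}\ \text{ in norm.}$$
If $m=\infty$, then $\beta^{-2}-\|B_{\lambda,0}\|\to\infty$.
2. Let $0<m<\infty$. There is $C$ such that for every large $\lambda$, all small $\varepsilon$ and all $\zeta$,
$$0\le\frac{\beta^4\|B_{\lambda,\zeta}\|^2}{\beta^{-2}-\|B_{\lambda,\zeta}\|}\le\frac C{\lambda+|\zeta|^2}.$$

*Proof.* Rotate $\zeta$ to the first axis and put $B(\Lambda,s)=\sqrt{R_\varepsilon}(\Lambda-2\Delta-2s\partial_1^2)^{-1}\sqrt{R_\varepsilon}$. Then
$$B_{\lambda,\zeta}=\gamma^{-1}B(\Lambda,s),\qquad\Lambda=\lambda+\tfrac12\mu\lambda^2+\tfrac12|\zeta|^2,\qquad s=\mu|\zeta|^2/\gamma^2 .$$
Comparing symbols gives $\|\partial_s^jB(\Lambda,s)\|\le j!\,b_\varepsilon$ for $\Lambda\geq1$. For bounded $\Lambda$,
$$B(1,0)-B(\Lambda,0)\to\psi(\Lambda)\sqrt R\otimes\sqrt R,\qquad\langle\phi_\varepsilon,\partial_sB(\Lambda,0)\phi_\varepsilon\rangle=-b_\varepsilon/d+O(1).\tag{5.6}$$
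The first limit is the definition of $\psi$. For the second statement, the Fourier transform of $\sqrt{R_\varepsilon}\phi_\varepsilon$ is radial and bounded by one. The spherical average of $2k_1^2(\Lambda+2|k|^2)^{-2}$ is
$$\tfrac1d(\Lambda+2|k|^2)^{-1}-\tfrac\Lambda d(\Lambda+2|k|^2)^{-2},$$
and the last term is integrable because $d\le3$.

If $m<\infty$, it follows that $V=B(1,0)-B_{\lambda,\zeta}$ is bounded and that $\langle\phi_\varepsilon,V\phi_\varepsilon\rangle\to\sigma(\ell+\theta)$. Decompose $\beta^{-2}-B_{\lambda,\zeta}$ along $\phi_\varepsilon$ and its orthogonal complement. The first diagonal entry tends to $\sigma\ell>0$. The off-diagonal blocks are bounded. The other diagonal block is at least $cb_\varepsilon\to\infty$. The Schur complement formula proves both limits. For $m=\infty$ use $\|B_{\lambda,0}\|\le b_\varepsilon/\gamma$.

For part 2 we use $B_{\lambda,\zeta}\le\gamma^{-1}B(1,s)$ and the bounds
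$$\|B(1,s)\|\le b_\varepsilon(1-c\min(s,1)),\qquad\|B(1,s)\|\le Cb_\varepsilon(1+s)^{-1/2}.$$
For small $s$, the first follows from (5.6), the spectral gap and the derivative bounds. It extends to all $s$ by monotonicity. For the second, the dilated convolution kernel is at most $(1+s)^{-1/2}\Gamma_1(\varepsilon(0,x_2,\dots,x_d))$. Its integral over a bounded set is at most $Cb_\varepsilon(1+s)^{-1/2}$.

Since $\mu b_\varepsilon\to\sigma m>0$, for large $\lambda$ and small $\varepsilon$ we obtain
$$\beta^{-2}-\|B_{\lambda,\zeta}\|\ge c\big(\lambda+\min(|\zeta|^2,1/\mu)\big),\qquad\beta^4\|B_{\lambda,\zeta}\|^2\le C(1+\mu|\zeta|^2)^{-1}.$$
These imply part 2. ∎

Let $Y(t,x,y)=u^\varepsilon(t,x)u^\varepsilon(t,y)$. Define
$$\mathcal KY(t)=\beta^2\int_{-\infty}^t(G_{t-s}\otimes G_{t-s})*\big[R_\varepsilon(x-y)Y(s,x,y)\big]ds,\qquad Y^\diamond=Y-\mathcal KY .$$
The term $\mathcal KY$ is the Itô correction of the product $Y$. Therefore $\mathbb EY^\diamond=\bar u^\varepsilon\otimes\bar u^\varepsilon$, and
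$$\int Y^\diamond d\Phi=\mathcal W(\Phi)\tag{5.7}$$
whenever the right side is defined by (3.1) and the left side converges absolutely in $L^1(\Omega)$. To see this, mollify $u^\varepsilon$ in space, so that $g_{t,x}\in L^2$. Then apply Itô's formula and remove the mollifier.

Define nonnegative symmetric measures $\Phi_n$ by
$$\beta^2\mathcal K^nf(t_0,x_0,x_0)=\int f(t_0-t,x_0-x,x_0-y)\,d\Phi_n .$$
Let $\pi(dt)$ be the time marginal of $\sum_{n\ge0}\Phi_n$. For fixed $\varepsilon$, $\mathcal K$ is a Volterra operator with bounded kernel. Hence
$$\beta^2\mathcal K^nY(t_0,x_0,x_0)=\sum_{j\ge n}\int Y^\diamond(t_0-t,x_0-x,x_0-y)\,d\Phi_j.\tag{5.8}$$

**Lemma 5.3.** For $\lambda\geq\lambda_0$ and $n\ge1$, with $C$ independent of $\lambda$,
$$\Big|\int e^{-\lambda t-i\zeta\cdot x}d\Phi_n\Big|\le C\beta^2\big(\beta^2\|B_{\lambda,\zeta}\|\big)^{n-1},\qquad\limsup_{\varepsilon\to0}\int e^{-\lambda t}\pi(dt)\le\frac C{\ell(\lambda,0)}.\tag{5.9}$$
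The last bound is zero if $m=\infty$. Moreover
$$\beta^2\mathbb E|u^\varepsilon(t)|_{L^2}^2\le\int_{[0,t]}|\bar u^\varepsilon(t-s)|_{L^2}^2\,\pi(ds)\le Ce^{\lambda_0t}.\tag{5.10}$$
Finally, let $\lambda>\lambda_0$ and $\mathfrak t_{\zeta,k}=\sqrt{R_\varepsilon}(\beta^{-2}-B_{\lambda,\zeta})^{-1}(\sqrt{R_\varepsilon}\,e^{ik\cdot r})$, a function of $r=x-y$. Then
$$\beta^2\int e^{-\lambda t+i\zeta\cdot\frac{x+y}2+ik\cdot r}R_\varepsilon(r)\,Y\,dt\,dx\,dy=\int e^{-\lambda t+i\zeta\cdot\frac{x+y}2}\,\mathfrak t_{\zeta,k}(r)\,Y^\diamond\,dt\,dx\,dy.\tag{5.11}$$
If $m<\infty$, then $\mathfrak t_{\zeta,k}$ is bounded in $L^1$, supported in $\{|r|\le C\varepsilon\}$, and its integral tends to $1/\ell(\lambda,\zeta)$.

*Proof.* By (5.2), $\mathcal K$ acts on functions $e^{\lambda t+i\zeta\cdot(x+y)/2}f(r)$ by $f\mapsto\beta^2\Gamma_{\lambda,\zeta}*(R_\varepsilon f)$. So the first integral in (5.9) equals
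$$\beta^{2n+2}\big\langle\sqrt{R_\varepsilon}\,\Gamma_{\lambda,\zeta},\;B_{\lambda,\zeta}^{n-1}\sqrt{R_\varepsilon}\,e^{i\zeta\cdot r/2}\big\rangle .$$
Positivity of $G$ gives $|\Gamma_{\lambda,\zeta}|\le\Gamma_{\lambda,0}\le\Gamma_1$, and $|\sqrt{R_\varepsilon}\Gamma_1|_{L^2}\le Cb_\varepsilon\le C\beta^{-2}$. This proves the first bound. The second follows by summing and using Lemma 5.2.

For (5.10), take expectations in (5.8) with $n=0$, integrate in $x_0$ and apply Cauchy–Schwarz. For (5.11), move $\mathcal K$ onto the test function and use
$$\mathfrak t_{\zeta,k}-\beta^2R_\varepsilon\,\Gamma_{\lambda,\zeta}*\mathfrak t_{\zeta,k}=\beta^2R_\varepsilon e^{ik\cdot r}.$$
The integrals converge by (5.10). The last assertion follows from Lemma 5.2. ∎

**Lemma 5.4.** Let $d=2$, $m<\infty$ and $\varsigma>0$. The covariance operator of $u^\varepsilon(t)$ on $H^{-\varsigma}$ converges in trace norm to that of $\int_0^tP_{t-s}*(\sqrt{\bar E}\,\xi(ds))$.

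*Proof.* The covariance of the Fourier modes $k,k'$ is $\int_0^t\hat G_{t-s}(k)\hat G_{t-s}(k')\,n(s,k,k')\,ds$, where
$$n(s,k,k')=\beta^2\iint e^{-ik\cdot x+ik'\cdot y}R_\varepsilon(x-y)\,\mathbb EY(s,x,y)\,dx\,dy.\tag{5.12}$$
By (5.10), $|n|\le Ce^{\lambda_0s}$. By (5.11), the Laplace transform of $n$ converges to that of $\hat{\bar E}(s,k-k')$. Thus $n$ converges weakly-$*$ in $s$, and the covariance of each pair of modes converges.

By (5.2) this covariance is bounded by $C(1+|k|)^{-1}(1+|k'|)^{-1}$. Dominated convergence gives weak convergence of the operators and convergence of their traces. For nonnegative operators these two facts imply convergence in trace norm. ∎

## 6 Moment bounds

### 6.1 Positive $m$

**Lemma 6.1.** Suppose that the $x$-marginal $\nu$ of $e^{\lambda t}|\Phi|$ belongs to $L^2(\mathbb R^d)$. Then
$$|F_\Phi|_\lambda\le|c_\lambda|_{L^2}|\nu|_{L^2},\qquad|f_\Phi|_\lambda\le|\bar u|_{L^\infty}|c_\lambda|_{L^1}^{1/2}|\nu|_{L^2}.$$

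*Proof.* By (5.3), $\langle g_{t,x},g_{t',x'}\rangle_\lambda\le e^{\lambda(t+t')/2}c_\lambda(x-x')$. Hence
$$|F_\Phi|_\lambda^2\le\iint e^{\lambda(t+t')}c_\lambda(x-x')c_\lambda(y-y')\,d|\Phi|\,d|\Phi|\le\iint c_\lambda(x-x')^2\,\nu(dx)\nu(dx').$$
The second step uses $2ab\le a^2+b^2$ and the symmetry of $\Phi$. Young's inequality gives the first claim, and the second is proved in the same way. The computation is justified by first mollifying $G$ in space, which does not increase the norms of $c_\lambda$. ∎

**Theorem 6.2.** Let $0<m<\infty$ and $p\ge2$. There are $C,\lambda$ such that $\|\beta u^\varepsilon(t,x)\|_{2p}^2\le Ce^{\lambda t}$ for all $t,x$ and all small $\varepsilon$.

*Proof.* Fix $T$ and let $X=\sup_{t\le T,x}e^{-\lambda t}\|\beta u^\varepsilon(t,x)\|_{2p}^2<\infty$. We evaluate all two-point functions at $(t,x,x)$.

Since $R_\varepsilon$ is positive definite, $v\mapsto\mathcal K^n(v\otimes v)$ is a nonnegative quadratic form. In the associated Hilbert space, $s\mapsto\mathbb E[u^\varepsilon|\mathcal F_s]$ is a continuous martingale. It starts from $\bar u^\varepsilon$ and has total quadratic variation $\mathcal K^{n+1}Y$. BDG and (5.9) give, for $n=0,1,2$,
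$$\|\beta^2\mathcal K^nY\|_p\le Ce^{\lambda t}+C_p\|\beta^2\mathcal K^{n+1}Y\|_p .$$

By (5.7) and (5.8), $\beta^2\mathcal K^3Y=\mathcal W(\Phi)$, where $\Phi$ is $\sum_{j\ge3}\Phi_j$ reflected at $(t,x,x)$ and restricted to nonnegative times. Let $\nu$ be the $x'$-marginal of $e^{-\lambda t'}\sum_{j\ge3}\Phi_j(dt',dx',dy')$. By (5.9) and Lemma 5.2(2),
$$|\hat\nu(\zeta)|\le C(\lambda+|\zeta|^2)^{-1}.$$
Thus both $|\nu|_{L^2}$ and $|c_\lambda|_{L^2}$ are at most $C\lambda^{d/4-1}$. Lemma 6.1 and (3.1) yield
$$X\le C_p\big(1+X^{1/2}+\lambda^{d/2-2}X\big),$$
with $C_p$ independent of $\lambda$ and $T$. Choose $\lambda$ large. ∎

### 6.2 The case $d=2$, $m=0$

Here we estimate time averages. For an interval $J$ put $A(J)=\beta^2\int_J|u^\varepsilon(t)|_{L^2}^2dt$. If $\|A(J)\|_p\le X|J|^\alpha$ for all $J\subset[0,t]$, then for nonincreasing $f\ge0$,
$$\Big\|\int_0^tf(t-s)A(ds)\Big\|_p\le X\int_0^\infty f(s)s^{\alpha-1}ds.\tag{6.1}$$

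**Theorem 6.3.** Let $d=2$, $m=0$, $\alpha\in(0,1)$ and $p,T<\infty$. For all intervals $J\subset[0,T]$,
$$\|A(J)\|_p\le C|J|^\alpha .$$
If $\mu=0$, then $\|A(J)\|_p\le C|J|^\alpha|u_0|^2_{H^{\alpha-1}}$ for all $u_0\in L^2$, with $C$ independent of $u_0$.

*Proof.* We may take $p$ large and, by density, $u_0\in C_c^\infty$. Let $D=1$ for the first claim and $D=|u_0|_{H^{\alpha-1}}^2$ for the second. Put $X(t)=\sup_{J\subset[0,t]}|J|^{-\alpha}\|A(J)\|_p<\infty$. It suffices to prove, uniformly in $r$, that
$$\Big\|\int_J\int Y^\diamond(t,x,x+r)\,dx\,dt\Big\|_p\le C|J|^\alpha\big(D+X(\sup J)\big).\tag{6.2}$$
Indeed, (5.8) then gives $X(t)\le C\int_{[0,t]}(D+X(t-s))\pi(ds)$. Since $\ell(\lambda,0)\to\infty$, (5.9) lets us choose $\lambda$ with $C\int e^{-\lambda s}\pi(ds)\le1/2$. Then $X(t)\le De^{\lambda t}$.

*Step 1: decomposition in time.* Write $X=X(\sup J)$. The mean of the integral in (6.2) is bounded by $\int_J|\bar u^\varepsilon|_{L^2}^2\le CD|J|^\alpha$. By Itô's formula, the remainder is $\sum_\pm M\big((\bar H+H)(\cdot,\cdot\pm r)\big)$, where
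$$\bar H(s)=\int_JG_{t-s}*\bar u^\varepsilon(t)\,dt,\qquad H(s)=\int_0^sk_{s,s'}*M(ds'),\qquad k_{s,s'}=\int_JG_{t-s}*G_{t-s'}\,dt.$$
Let $L_n=2^n|J|$ and $J_n=\{s\geq0:\sup J-s\in[L_n-|J|,2L_n-|J|]\}$ for $n\ge0$. For $s\in J_n$ and nonincreasing $f\geq0$,
$$\int_{J\cap(s,\infty)}f(t-s)\,dt\le2^{1-n}\int_0^{2L_n}f.\tag{6.3}$$

For the first claim, $|\bar H|\le C|J|$, so its contribution is at most $C|J|X^{1/2}$. For the second, $|P_t*u_0|_{L^\infty}\le C\sqrt D\,t^{\alpha/2-1}$. By (6.3), $|\bar H|\le C\sqrt D\,2^{-n}L_n^{\alpha/2}$ on $J_n$, and the contribution is at most $C|J|^\alpha\sqrt{DX}$.

Fix $0<\vartheta<\min(1-\alpha,\alpha/8)$. We will show that
$$\Big\|\sup_{s\in J_n}|H(s)|_{L^\infty}\Big\|_{2p}\le C\,2^{-n(1-\vartheta)}L_n^{\alpha/2}X^{1/2}.\tag{6.4}$$
Given this, BDG yields $\|M(H)\|_p^2\le C\sum_n4^{-n(1-\vartheta)}L_n^{2\alpha}X^2\le C|J|^{2\alpha}X^2$, and likewise for the translates of $H$. This proves (6.2).

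*Step 2: decomposition in frequency.* By parabolic scaling we may assume $L_n=X=1$ in (6.4), provided that our constants are uniform in $\mu\ge0$ and in the time horizon. Let $\Pi_N$, $N\in2^{\mathbb Z}$, be Littlewood–Paley projections. Put $q=2p$, $\omega=\min(N^2,1/\mu)$ and $\bar\omega=N\sqrt\omega\ge\omega$. For $0\le t_1\le t_2$,
$$N^{2/q}|\Pi_NG_{t_1}*G_{t_2}|_{L^q}\le C\omega\,e^{-c\omega(t_1+t_2)}\big(1+\bar\omega(t_2-t_1)\big)^{-1/4}.\tag{6.5}$$
Without the last factor, this follows for all $q\in[2,\infty]$ from (5.1) and Hausdorff–Young. When $\mu N^2$ is bounded, the exponential absorbs the last factor.

When $\mu N^2$ is large, scale to $\mu=1$. By (5.5) the multiplier is a combination of terms $e^{-(t_1+t_2)/2}\varpi^{-2}e^{\pm i\tau\varpi}$ with $\tau=t_2\pm t_1$. The factor $e^{\pm i\tau(\varpi-|k|)}$ is a symbol of order zero with seminorms polynomial in $\tau$. The standard dispersive estimate $|\Pi_Ne^{\pm i\tau|\nabla|}\delta_0|_{L^\infty}\le CN^2(1+N\tau)^{-1/2}$ therefore gives (6.5) for $q=\infty$, with exponent $-1/2$. Interpolation with $L^2$ proves (6.5) for $q\ge4$.

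By (6.3) and (6.5), for $s\in J_n$,
$$N^{2/q}|\Pi_Nk_{s,s'}|_{L^q}\le C2^{-n}\min(1,\omega)\,e^{-c\omega(s-s')}\big(1+\bar\omega(s-s')\big)^{-1/4}.\tag{6.6}$$
Let $K_N=(1+\bar\omega)/\min(1,\omega)$. Apply Bernstein's inequality, BDG at each point, Minkowski's inequality and (6.1). This gives
$$\begin{aligned}\big\||\Pi_NH(s)|_{L^\infty}\big\|_q^2&\le C\Big\|\int_0^sN^{4/q}|\Pi_Nk_{s,s'}|^2_{L^q}A(ds')\Big\|_p\\&\le C4^{-n}\min(1,\omega)^2(\omega\bar\omega)^{-\alpha/2}\le C4^{-n}K_N^{-\alpha/2}.\end{aligned}$$

For $s'<\tilde s<s$, the bounds (5.1) and (5.4) give
$$N^{2/q}|\Pi_N(k_{s,s'}-k_{\tilde s,s'})|_{L^q}\le C\bar\omega\,|s-\tilde s|^{1/2}e^{-c\omega(\tilde s-s')}.$$
Using (6.6) for $\tilde s<s'<s$, the same argument yields
$$\big\||\Pi_N(H(s)-H(\tilde s))|_{L^\infty}\big\|_q\le CK_N|s-\tilde s|^{\alpha/2}.$$
Take the geometric mean of the two estimates, with weights $1-\vartheta$ and $\vartheta$. If $q\vartheta\alpha>2$, Kolmogorov's criterion gives
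$$\Big\|\sup_{s\in J_n}|\Pi_NH(s)|_{L^\infty}\Big\|_q\le C2^{-n(1-\vartheta)}K_N^{-c}.$$
Since $K_N\ge\max(\bar\omega,1/\bar\omega)$ and $\bar\omega$ at least doubles with $N$, the sum over $N$ converges. This proves (6.4). ∎

## 7 Well-posedness of the limit equation – Proof of Theorem 4.1

The main point is pathwise uniqueness. The square root in (1.3) is not Lipschitz, and $E$ starts from zero.

Let $E$ be a solution and fix a time horizon $T$. For $s<t'$ set
$$U_s(z')=\bar u(z')+M\big(P(z'-\cdot)1_{[0,s]}\big),$$
with $U_s=\bar u$ for $s\le0$. Then $\|U_s(z')\|_p\le C(t'-s)^{-1/4}$ for $0\le s<t'\le T$. Formula (3.2) reads
$$\mathcal W(\Phi)=\int\Phi\bar u^2+2\int\Big(\int\Phi(z')P(z'-w)U_s(z')\,dz'\Big)M(dw).$$
Let $\delta$ be small and $\Lambda=\delta^{-2}$. Define
$$S(z)=\int\mathcal R_\Lambda(z-z')\int_0^\infty\Lambda e^{-\Lambda\tau}\,U_{t'-\tau}(z')^2\,d\tau\,dz',\qquad k_\Lambda(t,x)=(1-e^{-\Lambda t})P_t(x)^2 .$$
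The transform of $k_\Lambda$ is $\ell_\Lambda-\ell$, so $\mathcal R=\mathcal R_\Lambda+\mathcal R_\Lambda*k_\Lambda*\mathcal R$. Hence (3.4) gives
$$E(z)=\mathcal W(\mathcal R_\Lambda(z-\cdot))+\mathcal R_\Lambda*k_\Lambda*E(z).$$
Expanding $U_{t'-\tau}^2$ by Itô's formula, we find
$$E(z)-S(z)=\mathcal N(z):=2M(H_z),\tag{7.1}$$
where
$$H_z(w)=\int\mathcal R_\Lambda(z-z')\,e^{-\Lambda(t'-s)}P(z'-w)\,U_s(z')\,dz'.$$

**Proposition 7.1.** Let $E_1,E_2$ be solutions with the same noise and put $e=\sqrt{E_1}-\sqrt{E_2}$. For $i=1,2$, uniformly in $t\le T$ and $x$,
$$\mathbb E\big[e\,(\sqrt{E_i}-\sqrt{S_i})\big]=o(1/\kappa_\Lambda)\qquad\text{as }\delta\to0 .$$

The proof is given in Subsection 7.1.

*Proof of Theorem 4.1.* Let $\tilde e=\sqrt{S_1}-\sqrt{S_2}$. Since $\mathcal R_\Lambda\ge0$, $\sqrt S$ is a Hilbert norm of $U$. The reverse triangle inequality and Itô's isometry give
$$\mathbb E\tilde e^2\le\mathcal R_\Lambda*k_\Lambda*\mathbb Ee^2 .$$
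The integral of $e^{-\lambda_0t}\mathcal R_\Lambda*k_\Lambda$ is $1-\ell(\lambda_0,0)/\ell_\Lambda(\lambda_0,0)\le1-c/\kappa_\Lambda$. Let $X=\sup_{t\le T,x}e^{-\lambda_0t}\mathbb Ee^2$. From $e^2\le\tilde e^2+2e(e-\tilde e)$ and Proposition 7.1,
$$X\le(1-c/\kappa_\Lambda)X+o(1/\kappa_\Lambda).$$
Letting $\delta\to0$ gives $X=0$. This is pathwise uniqueness.

Proposition 8.1, which does not use this section, constructs a solution on some probability space. Weak existence and pathwise uniqueness imply strong existence and uniqueness in law, by the general Yamada–Watanabe theorem of [14].

Finally suppose that $u_0\ne0$ and that $u$ is Gaussian. The martingales $\langle u(t)-u_0,\varphi\rangle-\int_0^t\langle u,\Delta\varphi\rangle ds$ are then Gaussian, so their quadratic variations are deterministic. Hence $E=\bar E$, which is positive for $t>0$. The term $I(F)$ in (3.4) is then a nonzero element of the second Wiener chaos. This contradicts $E=\bar E$. ∎

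### 7.1 Proof of Proposition 7.1

Let $d=2$. Then $\kappa_\Lambda\asymp\log(1/\delta)$. By (3.3) and Young's inequality,
$$\|\mathcal N\|_2\le C\,|\mathcal R_\Lambda1_{t\le T}|_{L^{4/3}}\,|t^{-1/4}e^{-\Lambda t}P|_{L^{4/3}}\le C\delta^{1/2}.$$
Since $|\sqrt E-\sqrt S|\le|\mathcal N|^{1/2}$, the proposition follows.

From now on $d=3$, so $\kappa_\Lambda\asymp1/\delta$. Now $\mathcal N$ itself has size $\delta$. We need a better bound where $E$ is small, and a cancellation elsewhere.

We use stochastic domination, in the spirit of [12]. For random variables with $\|X\|_p\le C_p\delta^{-C}$, write $X\prec Y$ if
$$\|(|X|-\delta^{-\eta}Y)_+\|_p\le C_{p,\eta,K}\,\delta^K\qquad\text{for all }p,\eta,K,$$
uniformly in all other parameters. This relation is transitive. It is preserved by sums, products, positive powers, and integration against deterministic measures of polynomially bounded mass. Singular deterministic factors are always absorbed into that measure. Bounded moments imply $X\prec1$, and $X\prec\delta^c$ implies $\mathbb E|X|\le C_\eta\delta^{c-\eta}$.

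A stochastic integral $X$ satisfies $X\prec\langle X\rangle^{1/2}$. This follows from the exponential martingale inequality, applied on each dyadic range of $\langle X\rangle$ between $\delta^K$ and $\delta^{-K}$.

**Lemma 7.2.** On bounded time intervals, and for $\delta\le h\le1$,
$$E(w)\prec E(z)+(|w-z|+\delta)^{7/4},\qquad E(t,x)-E(t-h^2,x)\prec h .$$

*Proof.* Suppose that $E(w)\prec E(z)+(|w-z|+\delta)^\alpha$ holds on every bounded time interval, for some $\alpha\in[0,1)$. This is true for $\alpha=0$. We have
$$M(f)^2\prec\int f^2E,\qquad I(F)^2\prec\iint F(w,w')^2E(w)E(w').$$
Also $P(z)\le C|z|^{-3}$, and a parabolic ball of radius $L$ has volume $cL^5$. Hence
$$\int P(z_1-w)P(z_2-w)|w-z_1|^{\alpha'}dw\le C|z_1-z_2|^{\alpha'-1}\qquad\text{for }\alpha'\in\{0,\alpha\}.$$
Let $|\Phi|\le L^{-5}$ be supported in a ball of radius $L$ whose center is within distance $h\ge\delta$ of $z$. The last two displays give
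$$\mathcal W(\Phi)\prec1+\frac{E(z)+(h+L)^\alpha}L.\tag{7.2}$$

Let $v$ be a space-time vector with $h=|v|+\delta\le1$. By (3.4), $E(z+v)+E(z-v)-2E(z)=\mathcal W(\Phi)$, where $\Phi$ is a second difference of $\mathcal R$. By (3.3),
$$|\Phi(z')|\le Ch^2\sum_{j=-1}^1\Psi(z+jv-z'),\qquad\Psi(y)=|y|^{-3}(h+|y|)^{-2}(1+|y|)^{-K}.$$
Split $\Psi$ into dyadic shells $|y|\asymp L$ and apply (7.2). We obtain
$$\mathcal W(\Phi)\prec h^2\sum_L\frac{L^2}{(h+L)^2(1+L)^K}\Big(1+\frac{E(z)+(h+L)^\alpha}L\Big)\le Ch\big(E(z)+h^\alpha\big).$$
Because $E(z-v)\ge0$, it follows that $E(z+v)\prec E(z)+h^{1+\alpha}$. For $h>1$ such a bound is trivial with any exponent. Starting from $\alpha=0$ we get exponent $1$, hence exponent $3/4$, and a second application gives $7/4$.

A first difference of $\mathcal R$ in time obeys the same bound as $\Phi$. With $\alpha=0$ this gives the second claim. ∎

**Lemma 7.3.** We have $\mathcal N\prec\delta$ and $\sqrt E-\sqrt S\prec\delta\sqrt E+\delta^{17/16}$. Moreover $\|\mathbb E[\mathcal N(z)|\mathcal F_{t-\delta^{2/3}}]\|_2\le C_K\delta^K$ for all $K$.

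*Proof.* We have $\int_{s''<s}P(z'-w'')^2dw''\le C(t'-s)^{-1/2}$, and $P(y)^2|y|^{7/4}$ is integrable on bounded time intervals. So Lemma 7.2 gives
$$(t'-s)^{1/2}U_s(z')^2\prec E(z)+(|z-z'|+\delta)^{7/4}+(t'-s)^{1/2}.\tag{7.3}$$
The two kernels in $H_z$ satisfy, for every $K$,
$$\mathcal R_\Lambda(y)\le C|y|^{-3}(1+|y|/\sqrt\delta)^{-K},\qquad (t^{-1/4}e^{-\Lambda t}P)(y)\le C|y|^{-7/2}(1+|y|/\delta)^{-K}.$$
Their convolution is therefore bounded by a multiple of
$$Q(y)=|y|^{-3/2}(1+|y|/\delta)^{-3/2}(1+|y|/\sqrt\delta)^{-K}.$$
The rapid decay lets us replace $|z-z'|$ by $\sqrt\delta$ and $t'-s$ by $\delta^2$ in (7.3). Thus
$$\|H_z(w)\|_p\le CQ(z-w),\qquad H_z(w)^2/Q(z-w)^2\prec E(z)+\delta^{7/8}.$$
The first bound proves the last claim, since $\delta^{1/3}/\sqrt\delta$ is a negative power of $\delta$.

Summing over dyadic shells gives $\int Q^2\le C\delta^2$ and $\int Q^2(|y|+\delta)^{7/4}\le C\delta^{2+11/8}$. Using Lemma 7.2 once more,
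$$\mathcal N(z)^2\prec\int H_z^2E\prec\delta^2\big(E(z)+\delta^{7/8}\big)\big(E(z)+\delta^{11/8}\big).$$
In particular $\mathcal N\prec\delta$. On the event $E\ge\delta^{11/8}$ we have $|\sqrt E-\sqrt S|\le|\mathcal N|/\sqrt E\prec\delta(\sqrt E+\delta^{7/16})$. On its complement we have $|\sqrt E-\sqrt S|\le|\mathcal N|^{1/2}\prec\delta^{17/16}$. ∎

We can now finish the proof of Proposition 7.1. Put $a=\sqrt{E_i}$, $\tilde a=\sqrt{S_i}$, $\eta=\delta^{1/24}$ and $\Theta=e/(2a+\eta)$. Since $\mathcal N=a^2-\tilde a^2$, Lemma 7.3 gives
$$e(a-\tilde a)-\Theta\mathcal N=\Theta(a-\tilde a)(a-\tilde a+\eta)\prec\frac{(\delta a+\delta^{17/16})\,\eta}{2a+\eta}\prec\delta^{25/24}.$$
Let $\Theta'=\Theta(t-\delta^{2/3},x)$. By Lemma 7.2 with $h=\delta^{1/3}$, we have $\Theta-\Theta'\prec\eta^{-2}\delta^{1/6}=\delta^{1/12}$. So $(\Theta-\Theta')\mathcal N\prec\delta^{13/12}$. Finally $\Theta'$ is $\mathcal F_{t-\delta^{2/3}}$-measurable, so $\mathbb E[\Theta'\mathcal N]=O(\delta^K)$ by Lemma 7.3. Hence $\mathbb E[e(a-\tilde a)]=o(\delta)$. ∎

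## 8 Convergence – Proofs of Theorems 4.2 and 4.3

We add a superscript $\varepsilon$ to $M$, $I$ and $\mathcal W$ when they refer to (1.1), and write $E^\varepsilon(g)=\int gE^\varepsilon$.

### 8.1 Proof of Theorem 4.2

Let $0<m<\infty$. For functions supported in $\{t\le T\}$, Theorem 6.2 gives
$$\|M^\varepsilon(f)\|_p\le C|f|_{L^2},\qquad\|E^\varepsilon(g)\|_p\le C|g|_{L^1}.\tag{8.1}$$
By separability, every sequence $\varepsilon\to0$ has a subsequence along which all finite-dimensional laws and moments of $(M^\varepsilon,E^\varepsilon)$ converge. Call the limit $(M,E)$.

**Proposition 8.1.** On an extension of the probability space there is a white noise $\xi$ such that $M=\sqrt E\,\xi$ and $E$ solves (1.3).

*Proof.* The limit satisfies (8.1). A bounded operator from $L^1$ to $L^2(\Omega)$ has a density, so $E(g)=\int g(z)E(z)dz$. This density has locally bounded moments of all orders.

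Let $\mathcal F_t$ be generated by the values of $M$ and $E$ on functions supported before time $t$. Call $f$ *elementary* if it is a step function of time with values in $C_c^\infty$. For such $f$,
$$\langle M^\varepsilon(f)\rangle=E^\varepsilon(f^2)+O(\varepsilon)\quad\text{in every }L^p(\Omega).\tag{8.2}$$
By uniform integrability, $M(f1_{[0,t]})$ is a martingale with quadratic variation $\int_0^t\int f^2E$. It is continuous by (8.1). In particular $E\ge0$, and backward time averages provide a predictable version of $E$. Take an independent white noise $\xi'$ and set
$$\xi(f)=M(fE^{-1/2}1_{E>0})+\xi'(f1_{E=0}).$$
By Lévy's characterization $\xi$ is a white noise, and $M=\sqrt E\,\xi$.

It remains to prove (3.4). Let $\lambda_1\geq\lambda_0$ be an exponent from Theorem 6.2 with $p=2$. Take $g=e^{-\lambda t}\chi(x)$, where $\lambda>2\lambda_1$, $\chi$ is real and $\hat\chi\in C_c^\infty$. Integrate (5.11) with $k=0$ against $\hat\chi$ and use (5.7). This gives
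$$E^\varepsilon(g)=\mathcal W^\varepsilon(\Phi^\varepsilon)+O(\varepsilon),\qquad\Phi^\varepsilon=e^{-\lambda t}\int\hat\chi(\zeta)e^{i\zeta\cdot\frac{x+y}2}\,\mathfrak t_{\zeta,0}(x-y)\frac{d\zeta}{(2\pi)^d}.$$
The spatial Fourier transform of $F_{\Phi^\varepsilon}$ at $(s_1,k_1,s_2,k_2)$ is
$$\hat\chi(k_1+k_2)\;\hat{\mathfrak t}_{k_1+k_2,0}\big(\tfrac{k_1-k_2}2\big)\int_0^\infty e^{-\lambda t}\hat G_{t-s_1}(k_1)\hat G_{t-s_2}(k_2)\,dt.$$
The middle factor is bounded and tends to $1/\ell(\lambda,k_1+k_2)$, by Lemma 5.3. For fixed $k_1,k_2$, the integral converges in $L^2(e^{\lambda_1(s_1+s_2)}ds_1ds_2)$ to its heat analogue. By (5.2) its norm in that space is at most $C(1+|k_1|)^{-1}(1+|k_2|)^{-1}$. This bound is square integrable on $\{|k_1+k_2|\le C\}$ because $d\le3$. Therefore
$$|F_{\Phi^\varepsilon}-F_\Phi|_{\lambda_1}\to0,\qquad\text{where }\Phi=\int g(z)\mathcal R(z-\cdot)\,dz$$
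and $F_\Phi$ is formed with the heat kernel. In the same way $|f_{\Phi^\varepsilon}-f_\Phi|_{\lambda_1}\to0$, and the deterministic terms in (3.2) converge.

Approximate $F_\Phi$ by finite sums $\sum c_jf_j\otimes f_j$ with elementary $f_j$. By (3.1), the error in the double integral is small uniformly in $\varepsilon$. By (8.2), $I^\varepsilon(f_j\otimes f_j)$ converges jointly with $(M^\varepsilon,E^\varepsilon)$ to $M(f_j)^2-E(f_j^2)=I(f_j\otimes f_j)$. Hence
$$\int gE=\mathcal W(\Phi)=\int g(z)\,\mathcal W(\mathcal R(z-\cdot))\,dz .$$
Uniqueness of Laplace and Fourier transforms gives (3.4) for almost every $z$. The right side of (3.4) is adapted and $L^2(\Omega)$-continuous. Replacing $E$ by a predictable version of it gives (3.4) for every $z$. ∎

By uniqueness in law, the whole family $(M^\varepsilon,E^\varepsilon)$ converges. We have
$$\langle u^\varepsilon(t),\varphi\rangle=\langle\bar u^\varepsilon(t),\varphi\rangle+M^\varepsilon(G_{t-\cdot}*\varphi).\tag{8.3}$$
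The first term converges locally uniformly in $t$, and $G_{t-\cdot}*\varphi\to P_{t-\cdot}*\varphi$ in $L^2$. This gives convergence of finite-dimensional laws and moments.

By (5.4) and (8.1), an increment of the last term in (8.3) over a time $h$ has $L^p(\Omega)$ norm at most $C\sqrt h$. So each real process (8.3) is tight. By Mitoma's theorem [15], this implies tightness in $C([0,T]:\mathcal S')$.

If $m=\infty$, then $\beta^2\mathbb E|u^\varepsilon(t)|_{L^2}^2\to0$ locally uniformly by (5.9) and (5.10). The last term in (8.3) therefore tends to zero in $L^2(\Omega)$. ∎

### 8.2 Proof of Theorem 4.3

Let $d=2$ and $m=0$. Let $Z_{s,t}$ be the solution operator of (1.2), driven by an independent noise. Its coupling may be any sequence satisfying Assumption 2.2 with the same $\theta$. Theorem 6.3 with $\alpha=1/8$ gives
$$\|\langle Z_{s,t}v,\varphi\rangle\|_4\le C|v|_{H^{-7/8}}.\tag{8.4}$$

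For $s<s+h\le T$ define
$$\mathsf D=u^\varepsilon(s+h)-\mathbb E[u^\varepsilon(s+h)|\mathcal F_s],\qquad\mathsf D'=Z_{s,s+h}u^\varepsilon(s)-P_h*u^\varepsilon(s).$$
By (5.1), $|G_t|^2_{H^{-\varsigma}}\le Ct^{\varsigma-1}$ for $0<\varsigma<1$. Combine this with BDG, (6.1) and Theorem 6.3. If $\alpha+\varsigma>1$, a stochastic convolution over a time $h$ has squared $L^4(\Omega:H^{-\varsigma})$ norm at most $Ch^{\alpha+\varsigma-1}$. For the heat equation started from $v$, the bound carries the factor $|v|^2_{H^{\alpha-1}}$.

Taking $\alpha=15/16$ shows that $u^\varepsilon(s)$ is bounded in $L^4(\Omega:H^{-1/8})$. Taking $\alpha=7/8$ then gives
$$\big\||\mathsf D|_{H^{-\varsigma}}\big\|_4^2+\big\||\mathsf D'|_{H^{-\varsigma}}\big\|_4^2\le Ch^{\varsigma-1/8},\qquad\varsigma\in\{1/2,\,7/8\}.\tag{8.5}$$

The next lemma says that the stored energy is negligible.

**Lemma 8.2.** Let $r(t)=\mathbb E[u^\varepsilon(t)|\mathcal F_s]-P_{t-s}*u^\varepsilon(s)$. Then $\mathbb E\int_s^T|r(t)|_{L^2}^2dt\to0$, and $\mathbb E|r(t)|_{H^{-7/8}}^2\to0$ for each $t>s$.

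*Proof.* The mean of $r$ tends to zero by Lemma 5.1. With $n$ as in (5.12), the variance of $\hat r(t,k)$ is
$$\int_0^s\big|\hat G_{t-s'}(k)-e^{-|k|^2(t-s)}\hat G_{s-s'}(k)\big|^2n(s',k,k)\,ds'.$$
It tends to zero and is at most $C(1+|k|)^{-2}$. This proves the second claim, and it handles $|k|\le K$ in the first.

By (5.1), the integral of the squared difference over $t\in[s,T]$ is at most $C|k|^{-2}e^{-\omega(k)(s-s')/2}$. Since $n$ is bounded, the frequencies $K\le|k|\le\mu^{-1/2}$ contribute at most $CK^{-2}$. By (5.10) and (5.12),
$$\int\frac{n(s',k,k)}{1+2|k|^2}dk\le C\int R_\varepsilon\Gamma_1\le C\log(1/\varepsilon).$$
So the frequencies $|k|\ge\mu^{-1/2}$ contribute at most $C\mu\log(1/\varepsilon)$, which tends to zero. ∎

**Lemma 8.3.** For fixed $s$ and $h$, in the trace norm on $H^{-7/8}$,
$$\mathbb E\big\|\operatorname{Cov}(\mathsf D|\mathcal F_s)-\operatorname{Cov}(\mathsf D'|\mathcal F_s)\big\|_{\rm tr}\to0 .$$

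*Proof.* Let $\eta>0$. By Lemma 5.4 there is an orthogonal projection $\Pi$ of $H^{-1/8}$ onto a finite-dimensional subspace of $C_c^\infty$ such that
$$\limsup_{\varepsilon\to0}\mathbb E|(1-\Pi)u^\varepsilon(s)|^2_{H^{-1/8}}\le\eta .$$
Let $u_\Pi$ solve (1.1) from time $s$ with data $(\Pi u^\varepsilon(s),0)$. Define $\mathsf D_\Pi$ and $\mathsf D_\Pi'$ by replacing $u^\varepsilon$ with $u_\Pi$.

The conditional covariances of $\mathsf D_\Pi$ and $\mathsf D'_\Pi$ are quadratic functions of the finite-dimensional vector $\Pi u^\varepsilon(s)$. Lemma 5.4 gives the same limit for the wave and heat equations. By polarization, the expected trace norm of their difference on $H^{-1/2}$ tends to zero. In particular $\limsup\mathbb E|\mathsf D_\Pi|_{H^{-1/2}}^2\le C$, with $C$ independent of $\Pi$. By linearity and the estimate preceding (8.5), $\limsup\mathbb E|\mathsf D'-\mathsf D_\Pi'|_{H^{-1/2}}^2\le C\eta$.

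After time $s$, the difference $u^\varepsilon-u_\Pi$ solves (2.1) with an $\mathcal F_s$-measurable free term. By Lemma 8.2 this term is $P_{t-s}*(1-\Pi)u^\varepsilon(s)+o(1)$ in $L^2(\Omega\times[s,T]\times\mathbb R^2)$. The first inequality of (5.10) holds for any free term. Applied conditionally, it gives
$$\limsup_{\varepsilon\to0}\beta^2\,\mathbb E\int_s^T|u^\varepsilon-u_\Pi|_{L^2}^2\,dt\le C\eta .$$
Since $|G_t|_{H^{-2}}\le C$, we get $\limsup\mathbb E|\mathsf D-\mathsf D_\Pi|_{H^{-2}}^2\le C\eta$. Interpolation with the $H^{-1/2}$ bounds gives $C\eta^{1/4}$ in $H^{-7/8}$.

For centered vectors, $\|\operatorname{Cov}X-\operatorname{Cov}X'\|_{\rm tr}\le\mathbb E\big[|X-X'|(|X|+|X'|)\big]$. The lemma follows on letting $\eta\to0$. ∎

*Proof of Theorem 4.3.* Fix finitely many times $t_i\le T$, test functions $\varphi_i$, and $F\in C_b^3(\mathbb R)$. Choose a partition $0=s_0<\dots<s_n=T$ containing the $t_i$, with mesh at most $h$ and $n\le C/h$. Define
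$$L_j=\sum_{t_i\le s_j}\langle u^\varepsilon(t_i),\varphi_i\rangle+\sum_{t_i>s_j}\langle Z_{s_j,t_i}u^\varepsilon(s_j),\varphi_i\rangle .$$
Then $L_n$ is an observable of (1.1), and $L_0$ is the same observable of (1.2).

Fix $j$, and use $\mathsf D,\mathsf D',r$ for the interval $[s_j,s_{j+1}]$. Let $\Theta(v)=\sum_{t_i\ge s_{j+1}}\langle Z_{s_{j+1},t_i}v,\varphi_i\rangle$. This functional is independent of $(\mathcal F_{s_j},\mathsf D,\mathsf D')$ and satisfies (8.4). We have
$$L_{j+1}=L+\Theta(\mathsf D)+\Theta(r(s_{j+1})),\qquad L_j=L+\Theta(\mathsf D'),$$
where $L$ depends only on $\mathcal F_{s_j}$ and $\Theta$. The term containing $r$ tends to zero by Lemma 8.2.

Expand $F$ to second order around $L$. The first-order terms have mean zero. Given $\mathcal F_{s_j}$, the average of $F''(L)\Theta(v)^2$ over $\Theta$ is a quadratic form on $H^{-7/8}$ of norm at most $C$. So the difference of the second-order terms tends to zero by Lemma 8.3. By (8.4) and (8.5), the remainders are at most $Ch^{9/8}$. Summing over $j$,
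$$\limsup_{\varepsilon\to0}|\mathbb EF(L_n)-\mathbb EF(L_0)|\le Ch^{1/8}.$$
Since $h$ is arbitrary, the result of [18] recalled in Section 4 gives convergence of the finite-dimensional laws.

For tightness, the equation for $\hat G$ and $|\hat G|\le1$ give $|\partial_t\hat G_t(k)|\le t^{-1}+|k|^2$. Hence $|(G_{t+h}-G_t)*\varphi|_{L^\infty}\le C\min(1,h/t)$ for $0<t\le T$. By (6.1) and Theorem 6.3, an increment of the last term in (8.3) over a time $h$ has $L^p(\Omega)$ norm at most $Ch^{\alpha/2}$. Mitoma's theorem completes the proof of part 1.

For part 2, second moments converge for every $m<\infty$, by Theorems 6.2 and 6.3. So the limit satisfies
$$\operatorname{Var}\langle u(t),\varphi\rangle=\int_0^t\int(P_{t-s}*\varphi)^2\,\bar E\,dx\,ds .$$
Letting $\varphi\uparrow1$, we see that the law of $u$ determines
$$\int_0^\infty e^{-\lambda t}\int\bar E\,dx\,dt=\frac1{m\lambda+\psi(\lambda)-\theta}\int_0^\infty e^{-\lambda t}|P_t*u_0|_{L^2}^2\,dt .$$
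For $u_0\ne0$ this function is nonzero and determines $(m,\theta)$.

Finally, if $\mu\log(1/\varepsilon)$ does not tend to zero, then along a subsequence $m\in(0,\infty]$. By Theorem 4.2 and part 2, the limit along that subsequence differs from the limit of (1.2). ∎
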